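\documentclass[10pt, reqno]{amsart}
\usepackage{amssymb,latexsym}

\newtheorem{Thm}{Theorem}

\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fU}{\mathfrak{U}}
\newcommand{\fV}{\mathfrak{V}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\p}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[On joins of varieties of groups]
{On joins of varieties of groups of large odd exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 20E10, 20F50; Secondary 20E07, 20F10}

\begin{abstract}
We construct two finitely based varieties of groups of finite exponent whose
join is not finitely based. Moreover, no algorithm decides whether the join of
two finitely based varieties of groups is finitely based. We also show that, in
the join of two suitable Burnside varieties, the free group of countably
infinite rank embeds in the free group of rank 2, although some countable group
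embeds in no finitely generated group of this variety. This answers a question
of Ol'shanskii.
\end{abstract}
\maketitle

A variety of groups is called {\em finitely based} if it can be defined by
finitely many laws. The {\em join} $\fU \vee \fV$ of varieties $\fU$ and $\fV$
is the least variety containing both, so its laws are the laws common to $\fU$
and $\fV$ (see \cite{N67}). The intersection of two finitely based varieties is
clearly finitely based. Their product need not be: Bryant \cite{B73} and Kleiman
\cite{K73} proved this for $\fB_4 \fB_2$, where $\fB_n$ denotes the Burnside
variety defined by the law $x^n=1$. The corresponding question for joins was
studied by Bryant \cite{B71}, who showed that the join of two finitely based
varieties is finitely based if one of them is nilpotent. Giri \cite{G74}
extended this result, covering in particular the case of a metabelian variety,
and recorded that no example of a join without a finite basis was known. Such
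an example for lattices was given by J\'onsson \cite{J74}. We have not found one
for groups in the later literature.

Some of our proofs use embedding theorems for the free Burnside groups $B(m,n)$
of large odd exponent. A subgroup $A$ of a group $G$ is a {\em $Q$-subgroup} if
every normal subgroup of $A$ is the intersection of $A$ with a normal subgroup
of $G$. Shirvanian \cite{Sh76} embedded $B(\infty,n)$ in $B(2,n)$, and Atabekian
showed that every noncyclic subgroup of $B(m,n)$ contains $B(2,n)$ (see Theorem
39.1 in \cite{O89}). Free $Q$-subgroups of infinite rank were constructed by
Ol'shanskii and Sapir \cite{OS02} and by Sonkin \cite{S03}, and Ivanov
\cite{I03} found them inside every noncyclic subgroup. Ivanov adjoins the
elements of an arbitrary auxiliary group as ``fake'' letters of length zero and
equates these letters with long words. In this way the long words receive
whatever values one wishes. For central letters this device goes back to Adian
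\cite{A71}; see also \cite{AO85}, \cite{AA18}.

Here we use central letters to prescribe the values of a law. They turn
the values of one word into the vertices of a Cayley graph, and the values of
two laws into its edges of two colors. A finite basis for the join would then
force all cycles of the graph to be generated by short ones. The $Q$-subgroups
allow us to make this graph depend on an arbitrary recursively enumerable set.
Treating laws as moves on the tuples that index central values of a word is in
the spirit of Kleiman's work \cite{K82} on undecidability in solvable varieties.

\begin{Thm}
Let $p$ and $r$ be distinct sufficiently large primes and $n=p^2r$. Then there
are two finitely based subvarieties of $\fB_n$ whose join is not finitely based.

Moreover, for every recursively enumerable set $T$ of positive integers there
are subvarieties $\fV_0, \fV_1, \fV_2, \dots$ of $\fB_n$, with a finite basis of
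$\fV_i$ computable from $i$, such that for $i \ge 1$ the join
$\fV_0 \vee \fV_i$ is finitely based if and only if $i \in T$. In particular, it
is undecidable whether the join of two finitely based varieties of groups is
finitely based.
\end{Thm}

The same tools settle a second question. Let $F_k(\fV)$ be the free group of
rank $k$ in $\fV$. In $\fB_n$, for large odd $n$, Shirvanian's embedding is
accompanied by Obraztsov's theorem that every countable group embeds in a
2-generator one (Theorem 35.1 in \cite{O89}). Ol'shanskii asked in
\cite[Problem 11.72]{KN} whether this is a general phenomenon: if $F_{k+1}(\fV)$
embeds in $F_k(\fV)$, must every countable group in $\fV$ embed in a
$k$-generator group in $\fV$? The answer is negative even when all free groups
of countable rank embed in $F_2(\fV)$.

\begin{Thm}
Let $p$ and $r$ be distinct sufficiently large primes and
$\fV = \fB_{3p} \vee \fB_{3r}$.

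\textup{(a)} The group $F_\infty(\fV)$ embeds in $F_2(\fV)$. Furthermore, every
countable group $K \in \fV$ with $K^{3p} \cap K^{3r} = 1$ embeds in a
$2$-generator group in $\fV$.

\textup{(b)} For every $k \ge 2$ there is a $k$-generator group in $\fV$ that
embeds in no $(k-1)$-generator group in $\fV$. There is also a countable group
in $\fV$ that embeds in no finitely generated group in $\fV$.
\end{Thm}

We write $g^h = h^{-1}gh$ and $[g,h] = g^{-1}g^h$, and $G^k$ is the subgroup
generated by all $k$th powers in $G$. We need three known facts, valid for every
sufficiently large odd integer $k$.

\begin{enumerate}
\item[(F1)] Every noncyclic subgroup of $B(2,k)$ contains a $Q$-subgroup of
$B(2,k)$ isomorphic to $B(\infty,k)$; see \cite{I03}.

\item[(F2)] A free group $F$ of finite rank at least 2 has an infinite subset
$\X$, the set of periods, with the following properties. Every element of
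$F/F^k$ is conjugate to a power of a period, and $F^k/[F^k,F]$ is a free abelian
group with basis $\{A^k \mid A \in \X\}$. See \cite{AO85} and Sects.\ 18, 19, 31
of \cite{O89}; compare \cite{AA18}.

\item[(F3)] Every recursively presented group in $\fB_k$ embeds in a
2-generator group that is finitely presented in the variety $\fB_k$; see
Corollary 1.2 in \cite{O19}.
\end{enumerate}
The first assertion of Theorem 1 will use only (F2).
\smallskip

{\em Proof of Theorem 1.}
We begin with the form of (F2) that introduces central letters.
\smallskip

(A) {\em Let $N$ be a free group of countably infinite rank and $Z$ a vector
space over $\FF_p$. Suppose that $\chi : N \to Z$ is constant on conjugacy
classes and on cosets of $N^p$, and that $\chi(u^k) = k\chi(u)$ for all
$u \in N$ and all integers $k$. Then there is a unique homomorphism
$\theta : N^p \to Z$ such that $\theta(u^p) = \chi(u)$ for all $u \in N$.}
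\smallskip

Uniqueness is clear. Let $F$ be a free factor of $N$ of finite rank at least 2.
By (F2), there is a homomorphism $\theta : F^p \to Z$ that vanishes on $[F^p,F]$
and sends $A^p$ to $\chi(A)$ for every period $A$. Any $u \in F$ can be written
as $(A^k)^f u_0$ with $A \in \X$, $f \in F$, $u_0 \in F^p$. Then
$u^p \equiv A^{pk}u_0^p$ modulo $[F^p,F]$, and so
$\theta(u^p) = k\chi(A) = \chi(u)$. By uniqueness, these homomorphisms agree
along an increasing chain of free factors with union $N$. This proves (A).
\smallskip

Next we define the varieties. Take variables $x,y,z,s,t$, put $Y = y^r$, and set
$$
W = [Y,Y^s]\,[Y^s,Y^t]\,[Y^t,Y^x]^2, \qquad e(x) = W^p .
$$
The notation $e(x)$ displays only the variable for which we will substitute
other words. Let $H = \la a,b \ra$ be a group given in the variety $\fB_r$ by
finitely many relators $\rho_1(a,b), \dots, \rho_l(a,b)$, where $l \ge 0$. Let
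$\fU$ be the variety defined by the laws
\begin{equation}\label{U}
z^n = 1, \qquad e(xz^r) = e(x), \qquad
e\bigl(x\,\rho_j(s,t)^z\bigr) = e(x) \quad (1 \le j \le l).
\end{equation}
For a word $v$ in two letters, let $\fU_v$ be the subvariety of $\fU$ defined by
the additional law
\begin{equation}\label{Uv}
e\bigl(x\,v(s,t)\bigr) = e(x).
\end{equation}
We also write $v$ for the element $v(a,b)$ of $H$. The theorem will follow from
two assertions about words $v$ and $w$.
\smallskip

(B) {\em If $v = 1$ in $H$, then $\fU_v = \fU$. Hence $\fU_v \vee \fU_w = \fU$
is finitely based.}
\smallskip

(C) {\em If $v$ and $w$ freely generate a subgroup of $H$ isomorphic to
$B(2,r)$, then $\fU_v \vee \fU_w$ is not finitely based.}
\smallskip

Under the hypothesis of (B), the word $v(s,t)$ is a product of $r$th powers and
conjugates of the words $\rho_j(s,t)^{\pm 1}$. Therefore \eqref{Uv} follows by
repeated application of \eqref{U}, and (B) is proved.

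To prove (C), we construct a group $K \in \fU$ in which all values of $e$ can be
listed. Note that $H$ is not cyclic, so $1,a,b$ are distinct. Let
$P = H \times \la c \ra$, where $c$ has order $r$. Let $N$ be the free group
with basis $\{y_f \mid f \in P\}$, on which $P$ acts by $y_f^h = y_{fh}$. The
group $M = N/[N,N]N^p$ is a vector space over $\FF_p$ with basis
$\{\delta_f \mid f \in P\}$, and $\delta_f h = \delta_{fh}$. The commutator
subgroup of $\bar N = N/[N,N,N]N^p$ is central. We identify it with
$\Lambda^2 M$, so that a commutator corresponds to the exterior product of the
images of its entries. For $m \in M$ and $\xi,\sigma,\tau \in P$, put
$$
\omega(m;\xi,\sigma,\tau) =
m \wedge m\sigma + m\sigma \wedge m\tau + 2\, m\tau \wedge m\xi ,
$$
and for $g \in H$ put $\omega_g = \omega(\delta_1; cg, a, b)$.
\smallskip

(D) {\em Let $g \in H$, $h \in P$ and $0 \ne \nu \in \FF_p$. The equality
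$\omega(m;\xi,\sigma,\tau) = \nu\,\omega_g h$ holds if and only if
$m = \mu\delta_h$ with $\mu^2 = \nu$ and
$(\xi,\sigma,\tau) = ((cg)^h, a^h, b^h)$.}
\smallskip

Sufficiency is immediate. Conversely, assume the equality and square both sides
in the exterior algebra of $M$. After division by 4 we get
$$
m \wedge m\sigma \wedge m\tau \wedge m\xi =
\nu^2\, \delta_h \wedge \delta_{ah} \wedge \delta_{bh} \wedge \delta_{cgh}
\ne 0 .
$$
Thus $m, m\sigma, m\tau, m\xi$ are linearly independent and span the same space
as $\delta_h, \delta_{ah}, \delta_{bh}, \delta_{cgh}$. In particular, the set
$S = \{1,\sigma,\tau,\xi\}$ has four elements, and $fS = \{h,ah,bh,cgh\}$ for
every $f$ in the support of $m$. If $f,f'$ are in this support, then
$\la f^{-1}f' \ra$ acts freely on $S$ by left multiplication. Its order divides
both 4 and $r$, so $f = f'$. Hence $m = \mu\delta_f$ for some $\mu \ne 0$.

Regard a basis element $\delta_{f_1} \wedge \delta_{f_2}$ as an oriented edge
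from $f_1$ to $f_2$. The left side of the original equality is the path
$f, f\sigma, f\tau, f\xi$ with coefficients $\mu^2,\mu^2,2\mu^2$. The right side
is the path $h,ah,bh,cgh$ with coefficients $\nu,\nu,2\nu$. These paths either
coincide or are opposite. In the second case $\mu^2 = -2\nu$ and
$\mu^2 = -\nu$, which is impossible. So they coincide, and (D) follows.
\smallskip

Since $\omega_{g'}h' = \omega(\delta_{h'}; (cg')^{h'}, a^{h'}, b^{h'})$,
assertion (D) also shows that the element $\nu\,\omega_g h$ determines $\nu$,
$g$ and $h$. Let $Z$ be the vector space over $\FF_p$ with basis
$\{d_g \mid g \in H\}$. The $d_g$ are our central letters. Define
$\chi : N \to Z$ by
$$
\chi(u) =
\begin{cases}
\nu d_g & \text{if the image of $u$ in $\bar N$ is $\nu\,\omega_g h$
for some $\nu \ne 0$, $g \in H$, $h \in P$,}\\
0 & \text{otherwise.}
\end{cases}
$$
As $\bar N$ has exponent $p$ and $\Lambda^2 M$ is central in it, $\chi$
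satisfies the hypotheses of (A). It is also invariant under $P$. By uniqueness,
the resulting epimorphism $\theta : N^p \to Z$ is invariant under $P$ and under
conjugation by $N$. We can therefore form the groups
$$
E = N/\ker\theta, \qquad K = E \rtimes P .
$$
The subgroup $N^p/\ker\theta$, which we identify with $Z$, is central in $K$.
The image of $u \in N$ in $E$ has $p$th power $\chi(u)$. In particular,
$K \in \fB_n$.

Give the variables $x,s,t,y$ any values in $K$, and let $\xi,\sigma,\tau$ be the
images of $x,s,t$ in $P$. The element $Y = y^r$ lies in $E$. If $m$ is its image
in $M$, then the image of $W$ in $\bar N$ is $\omega(m;\xi,\sigma,\tau)$. By
(D), the value of $e(x)$ lies in $Z$ and
\begin{equation}\label{val}
e(x) =
\begin{cases}
\mu^2 d_g & \text{if $m = \mu\delta_h$ and
$(\xi,\sigma,\tau) = ((cg)^h,a^h,b^h)$,}\\
0 & \text{if no such $\mu \ne 0$, $g \in H$, $h \in P$ exist.}
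\end{cases}
\end{equation}

We check that $K \in \fU$. Replacing $x$ by $xz^r$ does not change $\xi$. If the
pair $(\sigma,\tau)$ is conjugate to $(a,b)$, then $\rho_j(\sigma,\tau) = 1$, so
replacing $x$ by $x\rho_j(s,t)^z$ does not change $\xi$ either. If this pair is
not conjugate to $(a,b)$, then both sides of the last law in \eqref{U} vanish.
Thus all the laws \eqref{U} hold in $K$.

Let $\Gamma$ be the graph with vertex set $H$ which has, for each $g \in H$, a
$v$-edge from $g$ to $gv$ and a $w$-edge from $g$ to $gw$. We consider chains in
$\Gamma$ with coefficients in $\FF_p$ and identify the space of 0-chains with
$Z$. By \eqref{val}, the value of $e(x)^{-1}e(xv(s,t))$ in $K$ is either 0 or of
the form $\mu^2(d_{gv} - d_g)$. So it is a multiple of the boundary of one
$v$-edge. The same holds for $w$.

Now we write down laws of the join. Let $F$ be the free group on $X_1,X_2$ and
$R = F^r$. Take a word $f = L_1 \cdots L_k \in R$, where each $L_i$ is one of
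the letters $X_1^{\pm 1}, X_2^{\pm 1}$. Put $x_0 = x$, and obtain $x_i$ from
$xL_1 \cdots L_i$ by substituting $v(s,t)$ for $X_1$ and $w(s,t)$ for $X_2$.
Define
$$
u_f = \prod_{i \,:\, L_i = X_1^{\pm 1}} e(x_{i-1})^{-1} e(x_i),
$$
with the factors in increasing order of $i$. In $\fU_v$ every factor of $u_f$ is
trivial. In $\fU_w$ the factors for the omitted indices $i$ are trivial. On
inserting them we get $u_f = e(x)^{-1}e(x_k)$, and this is trivial by \eqref{U}
because $f \in R$. Hence $u_f = 1$ is a law of $\fU_v \vee \fU_w$.

Let $\gamma_f$ be the 1-cycle given by the closed path in $\Gamma$ that starts
at $1$ and is labelled by $f(v,w)$. Let $\gamma_f'$ be its part supported on
$v$-edges. Substitute $x = c$, $s = a$, $t = b$, $y = y_1$. Then
$m = r\delta_1$, and \eqref{val} shows that $u_f$ takes the value
$r^2 \p\gamma_f'$. Note that $r^2 \ne 0$ in $\FF_p$.

Suppose that $\fU_v \vee \fU_w$ has a finite basis of laws
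$\lambda_1 = 1, \dots, \lambda_q = 1$. There is an integer $L$ such that, in the
absolutely free group, each $\lambda_j$ is a product of at most $L$ conjugates
of substitution instances of the defining words of $\fU_v$ and their inverses,
and also a product of the same kind for $\fU_w$. The words \eqref{U} vanish in
$K$, and $Z$ is central. Therefore every value of $\lambda_j$ in $K$ has the
form
\begin{equation}\label{short}
\p\alpha = \p\beta ,
\end{equation}
where the chain $\alpha$ is supported on at most $L$ of the $v$-edges and
$\beta$ is supported on at most $L$ of the $w$-edges.

The law $u_f = 1$ is a consequence of the basis, so its values in $K$ lie in the
subgroup generated by the values of the $\lambda_j$. Thus
$\p\gamma_f' = \sum_i \p\alpha_i$ for finitely many pairs $(\alpha_i,\beta_i)$
as in \eqref{short}. The chain
$$
\kappa = \gamma_f - \sum_i (\alpha_i - \beta_i)
$$
is a cycle. Its part on the $v$-edges, namely $\gamma_f' - \sum_i \alpha_i$, is
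a cycle, and hence so is its part on the $w$-edges. The edges of either color
form disjoint circuits of length $r$, so $\kappa$ is a linear combination of
such circuits. Each $\alpha_i - \beta_i$ is a cycle supported on at most $2L$
edges, so it is a linear combination of circuits of length at most $2L$. We
conclude that every $\gamma_f$ is a linear combination of circuits of length at
most $\max(2L,r)$.

We may discard the circuits outside the component $\Gamma_0$ of the vertex 1. By
the hypothesis of (C), $\Gamma_0$ is the Cayley graph of $F/R = B(2,r)$. Hence
$f \mapsto \gamma_f$ induces an isomorphism of $F/R$-modules
$$
R/[R,R]R^p \cong H_1(\Gamma_0;\FF_p).
$$
Up to translation, $\Gamma_0$ has only finitely many circuits of bounded length,
so this module is finitely generated. It follows that $R/[R,F]R^p$ is finite.
But $R/[R,F]$ is free abelian of infinite rank by (F2). This contradiction
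proves (C).

Taking $H = B(2,r)$, $l = 0$, $v(s,t) = s$ and $w(s,t) = t$, we obtain the first
assertion of Theorem 1. Each of the two varieties is defined by three explicit
laws.
\smallskip

For the second assertion we need a computable sequence of words whose values can
be prescribed. By (F1), there are words $u_0,u_1,u_2,\dots$ in $a_1,a_2$ that
freely generate a $Q$-subgroup of $B(2,r)$ isomorphic to $B(\infty,r)$. Let
$G \in \fB_r$ be countable and $g_0,g_1,g_2 \in G$. Extend these three elements
to a generating sequence $(g_j)$ of $G$, and factor $B(2,r)$ by the normal
closure of the kernel of the map $u_j \mapsto g_j$. We get a countable group in
$\fB_r$ which contains $G$ and has elements $h_1,h_2$ such that
\begin{equation}\label{three}
u_j(h_1,h_2) = g_j, \qquad j = 0,1,2 .
\end{equation}
Define a computable sequence of words by $w_0 = u_0$ and
$w_{i+1} = w_i(u_1,u_2)$.
\smallskip

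(E) {\em For any elements $g_0,\dots,g_k$ of a countable group $G \in \fB_r$,
some countable group in $\fB_r$ containing $G$ has elements $h_1,h_2$ with
$w_i(h_1,h_2) = g_i$ for $0 \le i \le k$.}
\smallskip

For $k = 0$ this follows from \eqref{three}. For $k > 0$, induction gives an
overgroup with elements $h_1',h_2'$ such that $w_i(h_1',h_2') = g_{i+1}$ for
$i < k$. Applying \eqref{three} to the triple $g_0,h_1',h_2'$ in this overgroup,
we obtain the required $h_1,h_2$.
\smallskip

Let $G_T$ be the quotient of $B(2,r)$ by the relations $w_j = 1$, $j \in T$. We
claim that, for a positive integer $i \notin T$, the elements $w_0,w_i$ freely
generate a copy of $B(2,r)$ in $G_T$. Indeed, a relation $f(w_0,w_i) = 1$ in
$G_T$ follows in $\fB_r$ from the relations $w_j = 1$ with $j \in T$ and
$j \le k$, for some $k \ge i$. Apply (E) to $G = B(2,r)$, taking for $g_0,g_i$
its free generators and putting all other $g_j$ equal to 1. This gives
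$f(g_0,g_i) = 1$, as claimed.

The group $G_T$ is recursively presented. By (F3), it embeds in a group
$H = \la a,b \ra$ that is finitely presented in $\fB_r$. Fix words in $a,b$ that
represent the two generators of $G_T$, and substitute them into $w_i$ to obtain
a word $v_i(a,b)$. Put $\fV_i = \fU_{v_i}$. The basis \eqref{U}, \eqref{Uv} of
$\fV_i$ is computable from $i$. If $i \in T$, then $\fV_0 \vee \fV_i$ is
finitely based by (B). If $i \ge 1$ and $i \notin T$, then it is not finitely
based by (C). Choosing $T$ nonrecursive gives the last statement of
Theorem 1. \qed
\smallskip

{\em Proof of Theorem 2.}
For a group $G$, put $D(G) = G^{3p} \cap G^{3r}$. If $F$ is an absolutely free
group, then $F/D(F)$ is the free group of the same rank in $\fV$. Since $p$ and
$r$ are coprime, $G^{3p}G^{3r} = G^3$ for every group $G$. We will use the
theorem of Levi and van der Waerden \cite{LW33} that groups of exponent 3 are
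nilpotent of class at most 3; in particular, they are locally finite.

Let $F$ be the free group of rank 2. The image of $F^{3r}$ in the infinite group
$B(2,3p)$ is $B(2,3p)^3$. This subgroup has finite index, so it is not cyclic.
By (F1), there are $u_1,u_2,\ldots \in F^{3r}$ whose images freely generate a
$Q$-subgroup of $B(2,3p)$ isomorphic to $B(\infty,3p)$. In the same way choose
$u_1',u_2',\ldots \in F^{3p}$ for the group $B(2,3r)$. Define a homomorphism
$\varphi : F_\infty \to F$ by sending the $i$th free generator to $u_iu_i'$.
Modulo $F^{3p}$ this element equals $u_i$, and modulo $F^{3r}$ it equals $u_i'$.

Let $K = F_\infty/R$ be a countable group in $\fV$, and let $J$ be the normal
closure of $\varphi(R)$ in $F$. Then $G = F/JD(F)$ is a 2-generator group in
$\fV$, and $\varphi$ induces a homomorphism $K \to G$. Suppose that
$\varphi(f) \in JD(F)$. Reducing modulo $F^{3p}$ and using the $Q$-subgroup
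property, we get $f \in RF_\infty^{3p}$. Similarly, $f \in RF_\infty^{3r}$.
Hence the kernel of $K \to G$ is contained in $D(K)$, and it is trivial when
$D(K) = 1$. For $R = D(F_\infty)$ we have $K = F_\infty(\fV)$, $D(K) = 1$ and
$G = F_2(\fV)$. This proves (a).
\smallskip

For (b), let $\iota(G)$ be the index in $G$ of the centralizer of $D(G)$. If $K$
is a subgroup of $G$, then $D(K) \le D(G)$, and so $\iota(K) \le \iota(G)$. We
first show that
\begin{equation}\label{upper}
\iota(G) \le 3^{k(k+1)/2} \quad \text{for every $k$-generator group $G \in \fV$.}
\end{equation}

In a free group $F$ we have $[F^{3p},F^{3r}] \le D(F)$, and
$g^{-3p}(gd)^{3p} \in D(F)$ whenever $d \in F^{3r}$. Therefore, in $G$, the
subgroups $G^{3p}$ and $G^{3r}$ commute, and $(gd)^{3p} = g^{3p}$ for all
$g \in G$ and $d \in G^{3r}$. It follows that $D = D(G)$ is abelian and
centralized by $G^3$, and that $p(1+g+g^2)$ annihilates the $G$-module $D$. By
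symmetry so does $r(1+g+g^2)$, and hence so does $1+g+g^2$. This means that
$D \rtimes (G/G^3)$ has exponent 3, and thus class at most 3. Consequently
$[G,G,G]$ centralizes $D$. So $G$ acts on $D$ through a $k$-generator group of
exponent dividing 3 and class at most 2, which proves \eqref{upper}.

It remains to construct, for $k = 2,3,\dots,\infty$, a $k$-generator group
$K \in \fV$ with $\iota(K) \ge 3^{k(k+1)/2}$, where for $k = \infty$ this means
that $\iota(K)$ is infinite. We again use central letters.

Let $F$ be free of rank 2. By (F2), $F^p/[F^p,F]$ is free abelian of infinite
rank. Its quotient by $(F^p \cap [F,F])/[F^p,F]$ embeds in $\mathbb{Z}^2$, so
the latter subgroup is a nonzero direct summand. Hence there is a homomorphism
from $F^p$ onto a group $\la z \ra$ of order 3 that is trivial on $[F^p,F]$ and
nontrivial on $F^p \cap [F,F]$. Factoring $F$ by its kernel, we get a group
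$E_p = \la a_p,b_p \ra$ with a central element $z$ of order 3 such that
$$
z \in [E_p,E_p], \qquad E_p/\la z \ra = B(2,p).
$$
Define $E_r = \la a_r,b_r \ra$ in the same way. Let $E$ be the central product
of $E_p$ and $E_r$ in which the two elements $z$ are identified.

Let $P = B(k,3)$, with free generators $t_1,t_2,\dots$, and let $I$ be the
two-sided ideal of $\FF_3P$ generated by all elements $1+t+t^2$, $t \in P$. In
each of the restricted regular wreath products $E_p \wr P$, $E_r \wr P$ and
$E \wr P$, the copies of $\la z \ra$ generate a normal subgroup that is central
in the base group. We identify it with the right module $\FF_3P$. Let $W_p$,
$W_r$ and $W$ be the quotients of these wreath products by $I$.

We claim that $W_p \in \fB_{3p}$. Let $g \in E_p \wr P$ have image $t \in P$. If
$t = 1$, then $g^{3p} = 1$. If $t \ne 1$, then $g^3$ lies in the base group, and
so $g^{3p} \in \FF_3P$. This element commutes with $g$ and is therefore fixed by
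$t$. Every element of $\FF_3P$ fixed by $t$ lies in $\FF_3P(1+t+t^2)$, which is
contained in $I$. This proves the claim. Similarly, $W_r \in \fB_{3r}$. The
subgroup of $W_p \times W_r$ formed by the pairs with equal images in $P$ is
$((E_p \times E_r) \wr P)/(I \times I)$, and it maps onto $W$. Hence
$W \in \fV$. Note that $W$ contains the module $M = \FF_3P/I$.

Place the elements $\alpha = a_pa_r$ and $\beta = b_pb_r$ of $E$ in the
coordinate $1 \in P$ of the base group. Let $K$ be the subgroup of $W$ generated
by
$$
g_1 = \alpha t_1, \qquad g_2 = \beta t_2, \qquad t_i \quad (i \ge 3).
$$
We compute in $E \wr P$. The element $g_1^{3r}$ has entry $\alpha^r$ in the
coordinates from $\la t_1 \ra$ and is trivial elsewhere. Likewise, $g_2^{3r}$
has entry $\beta^r$ in the coordinates from $\la t_2 \ra$ and is trivial
elsewhere. The two supports meet only in 1. Hence the commutator subgroup of
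$\la g_1^{3r}, g_2^{3r} \ra$ is the commutator subgroup of
$\la \alpha^r,\beta^r \ra$, placed in the coordinate 1. Modulo $\la z \ra$, the
elements $\alpha^r,\beta^r$ equal $a_p^r,b_p^r$ and generate $E_p$. So this
commutator subgroup is $[E_p,E_p]$, and it contains $z$. Thus $K^{3r}$ contains
the generator $1+I$ of $M$, and by symmetry so does $K^{3p}$. Since $K$ maps
onto $P$, it follows that $M \le D(K)$. Therefore $\iota(K)$ is at least the
order of the group of automorphisms that $P$ induces on $M$.

Let $\Lambda$ be the exterior algebra over $\FF_3$ on $k$ generators $\xi_i$,
taken modulo terms of degree at least 3, and let $\Lambda^+$ be its ideal of
elements without constant term. Every $\xi \in \Lambda^+$ has $\xi^2 = 0$, so
$u = 1+\xi$ satisfies $1+u+u^2 = 0$ and $u^3 = 1$. Hence $t_i \mapsto 1+\xi_i$
defines a ring homomorphism $\FF_3P \to \Lambda$ that vanishes on $I$. An
element of $P$ acting trivially on $M$ belongs to $1+I$ and is therefore sent to
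1. On the other hand, $[1+\xi_i,1+\xi_j] = 1+2\xi_i\xi_j$, so $P$ maps onto the
group $1+\Lambda^+$, which has order $3^{k(k+1)/2}$. We obtain
$\iota(K) \ge 3^{k(k+1)/2}$.

By \eqref{upper}, for finite $k$ the group $K$ embeds in no $(k-1)$-generator
group in $\fV$. For $k = \infty$ it is countable and embeds in no finitely
generated group in $\fV$. This proves (b). \qed
\smallskip

We close with what the method leaves open. The varieties of Theorem 1 contain
$\fB_r$, and the proof depends on the infinitely many independent relations of
$B(2,r)$. It therefore does not show whether two finitely based locally finite
varieties can have a join without a finite basis. We also do not know whether
this can happen inside a Burnside variety of prime exponent, or whether
$\fB_m \vee \fB_n$ is finitely based for all $m$ and $n$.

\end{document}
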